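\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\dAP}{$d$-\textsc{dimAP}\xspace}
\newcommand{\dAPplus}{$d$-\textsc{dimAP}+\xspace}

\title{Minimum $d$-dimensional arrangement below the logarithmic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Minimum $d$-Dimensional Arrangement Problem (\dAP) asks for a placement of the $n$ vertices of a weighted graph on distinct points of a $d$-dimensional grid with least total weighted edge length. For $d=2$ it is the basic model of placement in chip design. For every $d\ge2$ the best known approximation ratio has been $O(\log n)$, and neither the spreading-metric LP nor the usual reduction to linear orderings can do better.

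We obtain the ratio $(\log n)^{\frac12+\frac1{2d}}\cdot(\log\log n)^{O(1)}$ in randomized polynomial time, for every fixed $d\ge 2$. In the plane this is $(\log n)^{3/4+o(1)}$. The algorithm needs no spare grid points, and its guarantee holds even against the best placement in the whole lattice $\Z^d$. It rounds a semidefinite relaxation by a martingale whose steps are chosen by discrepancy minimization. As a consequence, we also get a sublogarithmic ratio for placement in $\Z^d$ with a bounded number of fixed pins.
\end{abstract}

\section{Introduction}

In the Minimum $d$-Dimensional Arrangement Problem (\dAP) the input is a graph $G=(V,E)$ with $n=N^d$ vertices and edge weights $w_{uv}\ge0$. We look for a bijection $g:V\to[N]^d$, where $[N]=\{1,\dots,N\}$, that minimizes
\[
\sum_{\{u,v\}\in E}w_{uv}\cdot\|g(u)-g(v)\| .
\]
The dimension $d$ is fixed, so the choice of norm affects only constant factors. We write $\|\cdot\|$ for the Euclidean norm. When $d=2$, the vertices model the cells of a circuit and the objective models its wire length.

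Gupta and Sidiropoulos \cite{GS} studied the generalization \dAPplus, in which $k$ terminals have prescribed positions. They gave approximation algorithms for it and showed that a factor polynomial in $k$ is unavoidable unless $\mathrm{P}=\mathrm{NP}$. Their ratios also contain a factor $\log n$ that comes from \dAP itself. This paper is about that factor.

\subsection{Previous work on \dAP}

Hansen \cite{Hansen} obtained the ratio $O(\log^2n)$ by recursive separation, and the separators of Arora, Rao and Vazirani \cite{ARV} improve this to $O(\log^{3/2}n)$. Even, Naor, Rao and Schieber \cite{ENRS} introduced the spreading-metric LP and reached $O(\log n\log\log n)$. Rotter and Vygen \cite{RV} noted that the tree embeddings of \cite{FRT} then give $O(\log n)$. To our knowledge this is still the best bound for every $d\ge2$. For $d=1$, semidefinite programming gives $O(\sqrt{\log n}\log\log n)$ \cite{CHKR,FL}.

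There are two obstacles to an improvement when $d\ge2$. First, the LP has integrality gap $\Omega(\log n)$ on expanders. Second, the algorithms of \cite{ENRS,RV} compute an ordering $b$ with small $\sum w_{uv}|b(u)-b(v)|^{1/d}$ and lay it along a space-filling curve. Rotter and Vygen proved that even for the best ordering, this sum can exceed the optimum of \dAP by a factor $\Omega(\log n)$. Their result invalidated the analysis of an $O(\sqrt{\log n})$-approximation claimed by Charikar, Makarychev and Makarychev \cite{CMM}. So a stronger relaxation helps only together with a different kind of rounding.

\subsection{Bounded and unbounded targets}

Following \cite{GS}, we call the problem \emph{bounded} if the target is $[N]^d$ and \emph{unbounded} if any injection into $\Z^d$ is allowed. Our algorithm outputs a bounded solution, and we compare it with the unbounded optimum. It therefore serves both versions, and every cubic grid in between. If $n$ is not a $d$-th power, we first add isolated vertices to reach $\lceil n^{1/d}\rceil^d$, which does not change the unbounded optimum.

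\subsection{Our results}

We give the first $o(\log n)$-approximation for \dAP with $d\ge2$ (Theorem~\ref{thm:main}). It follows from an embedding theorem (Theorem~\ref{thm:embed}): a metric of negative type with distances at least $1$, whose balls of radius $r$ have $O(r^d)$ points, admits a random bijection onto $[N]^d$ that stretches every pair by $\tilde O((\log n)^{1/2+1/(2d)})$ in expectation. Here $\tilde O$ hides a power of $\log\log n$ that depends on $d$. Together with the method of \cite{GS}, the embedding also applies to fixed pins (Theorem~\ref{thm:pins}).

\begin{center}
\begin{tabular}{|l||c|c|}
\hline
\textbf{Problem} & \textbf{Previous factor} & \textbf{New factor}\\
\hline\hline
$2$-\textsc{dimAP}, bounded or unbounded & $O(\log n)$ \cite{RV} & $\tilde O((\log n)^{3/4})$\\
\hline
\dAP, bounded or unbounded & $O(\log n)$ \cite{RV} & $\tilde O((\log n)^{1/2+1/(2d)})$\\
\hline
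Unbounded \dAPplus & $O(k^{1/d}\log n)$ \cite{GS} & $\tilde O(k^{1/d}\log (2k)(\log n)^{1/2+1/(2d)})$\\
\hline
\end{tabular}
\end{center}

As $d$ grows, the exponent tends to $1/2$, the best exponent known for sparsest cut. We do not reach $1/2$ for any fixed $d$, so the bound claimed in \cite{CMM} remains open.

\subsection{Our techniques}

We move all the vertices around a torus of side $N$, in steps of decreasing length. In this outline we ignore powers of $\log\log n$.

\paragraph{Adding the scales in squares.}
A recursive placement pays for an edge at each of $\log n$ scales, and these payments add up. We instead give each scale a displacement that varies slowly along the metric, and multiply it by one random sign. The contributions to an edge then add in squares, as in Euclidean embeddings \cite{Rao,KLMN}. The random zero sets of Chang, Naor and Ren \cite{CNR} bound the total by $\sqrt{\log n}$. The difficulty is to keep the vertices from piling up.

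\paragraph{Balancing the displacements.}
At scale $r$, clusters of at most about $r^d$ vertices move by a distance of about $R=\Lambda r$. A cube of side $R$ holds as many vertices as $\Lambda^d$ full clusters. The method of Beck and Fiala \cite{BF} chooses the displacements so that, in every such cube, they look uniform and independent of the current positions, up to a relative error $\Lambda^{-d}$. Summing this error over all scales would force $\Lambda^d\approx\log n$, which gains nothing in the plane.

\paragraph{Removing the error before the coin is tossed.}
The main idea is to cancel the error by a small correction, after which all moments of low degree are exactly right. The correction depends on the current positions, so it may change an edge by a fraction $\gamma\approx\Lambda^{-d}$ of its \emph{current} length. But we apply it before drawing the random sign, and so it multiplies the expected squared length by only $1+O(\gamma^2)$. Thus $\Lambda^d\approx\sqrt{\log n}$ suffices, and the stretch is $\Lambda\sqrt{\log n}$. The final density is so close to uniform, for every outcome of the signs, that we can fill the grid exactly.

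\subsection{Organization}

Section~\ref{sec:algo} describes the algorithm, analyzes it assuming four lemmas, and then proves the lemmas. Section~\ref{sec:pins} treats fixed pins.

\section{An algorithm for \dAP}\label{sec:algo}

\subsection{The semidefinite program}

A metric $\rho$ has \emph{negative type} if $\sqrt\rho$ embeds isometrically in Euclidean space. We add this requirement to the spreading LP, as was done in \cite{CHKR,FL} for $d=1$:
\begin{equation}\tag{SDP}\label{sdp}
\begin{aligned}
\min\ \sum_{\{u,v\}\in E}&w_{uv}\cdot\rho(u,v)\\
\sum_{v\in S}\rho(u,v)&\ge(|S|-1)^{1+1/d}/6 &&\forall S\subseteq V,\ u\in S\\
\rho(u,v)&\ge1&&\forall u\ne v\\
\rho&\ \text{ a metric of negative type.}
\end{aligned}
\end{equation}
The spreading constraints can be separated by sorting, so the program is solvable in polynomial time. For every injection $g:V\to\Z^d$, the metric $\|g(u)-g(v)\|_1$ is feasible. Indeed, $\ell_1$ has negative type, and the $j$-th nearest neighbor of a lattice point is at distance at least $j^{1/d}/3$. Hence the value of \eqref{sdp} is at most $\sqrt d$ times the unbounded optimum.

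Fix a feasible $\rho$. The spreading constraint for the closed ball $S=B(u,r)$ gives $|S|-1\le(6r)^d$, so
\begin{equation}\label{eq:growth}
|B(u,r)|\le(7r)^d\qquad\text{for all }r\ge1 .
\end{equation}

\subsection{Notation and parameters}

Let $L=\lceil\log_2n\rceil$ and $K=\lceil\log_2L\rceil$, and set
\[
\gamma=\frac1{K\sqrt L},\qquad \delta=K^{-a_1},\qquad \eps=\delta\gamma,\qquad D=K^{a_2},\qquad \Lambda=\big(K^{a_3}\sqrt L\big)^{1/d}.
\]
The integers $a_1,a_2,a_3\ge2$ depend only on $d$. They are chosen in this order, in the proofs of Lemmas~\ref{lem:correct}, \ref{lem:flat} and~\ref{lem:balance}. The letter $C$ denotes constants that depend on $d$ but not on $a_1,a_2,a_3$, and it may change from line to line. We assume that $n$ is large in terms of $d$, since otherwise every bijection has constant stretch.

Let $I=[-\frac12,\frac12]^d$. For a function $F(y,z)$ on $I\times I$, put $\bar F(y)=\int_IF(y,z)\,dz$. Let $\Pi_j$ be the space of polynomials on $I\times I$ of degree at most $j$ in each of the $2d$ variables. We use three classical facts. For $P\in\Pi_j$, expansion in Legendre polynomials and Markov's inequality give
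\begin{equation}\label{eq:poly}
\|P\|_\infty\le(j+1)^{2d}\|P\|_2,\qquad \|\partial P\|_\infty\le2j^2\|P\|_\infty ,
\end{equation}
where $\partial$ is any first partial derivative and the norms are taken over $I\times I$. Also, if $F$ is $1$-Lipschitz, then its Bernstein polynomial $P\in\Pi_D$ satisfies
\begin{equation}\label{eq:bern}
\|P-F\|_\infty\le C/\sqrt D,\qquad \|P\|_\infty\le\|F\|_\infty .
\end{equation}
We describe the algorithm in real arithmetic. All estimates tolerate inverse-polynomial additive errors, so polynomial precision is enough.

\subsection{Rounding}

\paragraph{Step 1: Computing a soft partition for each scale.}
Let $r_i=N2^{-i}/\Lambda$ for $0\le i\le h$, where $h$ is the last index with $r_h\ge1$. Let $q=(2d+2)K$. A \emph{soft partition at scale $r$} is a list of pairs $(\cP_c,\theta_c)$, $0\le c\le q$, such that
\begin{itemize}
\item each $\cP_c$ is a partition of $V$ into parts of size at most $2(7r)^d$;
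\item each $\theta_c$ maps $V$ to $[0,1]$, and $\max_c\theta_c(x)=1$ for every $x\in V$.
\end{itemize}
It assigns to a pair $u,v$ the length $\ell(u,v)=\sum_c\ell^c(u,v)$, where
\[
\ell^c(u,v)=\begin{cases}|\theta_c(u)-\theta_c(v)|&\text{if $u,v$ lie in the same part of $\cP_c$,}\\ \max\{\theta_c(u),\theta_c(v)\}&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:soft}
In polynomial time one can sample soft partitions at the scales $r_0,\dots,r_h$ whose lengths $\ell_0,\dots,\ell_h$ satisfy, for all $u,v\in V$,
\[
\E\Big[\Big(\sum_{i}r_i^2\,\ell_i(u,v)^2\Big)^{1/2}\Big]\le K^C\sqrt L\cdot\rho(u,v).
\]
\end{lemma}

The proof is in Section~\ref{sec:soft}.

We next build maps $f_0,f_1,\dots,f_{t_*}:V\to\R^d$, starting from $f_0\equiv0$. Each scale is used for $m=K+2$ rounds, so $t_*=m(h+1)$. For every $t\ge0$, put $R_t=N2^{-\lfloor t/m\rfloor}$. Note that
\begin{equation}\label{eq:times}
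R_0=R_1=N,\qquad R_{t+m}=R_t/2,\qquad \sum_{j>t}R_j\le2mR_t,\qquad t_*\le\gamma^{-2}\le L^2 .
\end{equation}
Round $t$, for $0\le t<t_*$, consists of Steps 2 to 4. It uses the scale $i=\lfloor t/m\rfloor$, for which $R_t=\Lambda r_i$.

\paragraph{Step 2: Choosing balanced displacements.}
The \emph{cells} of round $t$ are the cubes $R_t(a+[0,1)^d)$ with $a\in\Z^d$. For a cell $Q$ with center $c_Q$, let $V_Q$ be the set of vertices $x$ such that $f_t(x)+N\Z^d$ meets $Q$. The meeting point is unique, and we write it as $c_Q+R_ty_x$ with $y_x\in I$. Cells that differ by a vector of $N\Z^d$ give the same set $V_Q$ and the same $y_x$. The sets $V_Q$ thus partition $V$, and we call them \emph{groups}. We apply the next lemma, which is proved in Section~\ref{sec:balance}.

\begin{lemma}\label{lem:balance}
Let $R=\Lambda r_i$. Suppose that $V$ is partitioned into groups of size at most $(4R)^d$, and that a point $y_x\in I$ is given for each $x\in V$. In polynomial time one can compute points $z_x\in I$ such that $\|z_u-z_v\|\le C\ell_i(u,v)$ for all $u,v$, and such that every group $S$ satisfies
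\begin{equation}\label{eq:balanced}
\Big|\sum_{x\in S}\big(P(y_x,z_x)-\bar P(y_x)\big)\Big|\le\eps R^d\|P\|_\infty\qquad\text{for all }P\in\Pi_D .
\end{equation}
\end{lemma}

\paragraph{Step 3: Correcting the displacements.}
If $t=0$, we set $z'_x=z_x$. If $t\ge1$, we obtain $z'_x$ by applying the following lemma to each group. Its proof is in Section~\ref{sec:correct}.

\begin{lemma}\label{lem:correct}
Let $S$ satisfy $|S|\le(4R)^d$ and \eqref{eq:balanced}. Suppose also that
\begin{equation}\label{eq:spread}
\Big|R^{-d}\sum_{x\in S}\varphi(y_x)-\int_I\varphi\Big|\le\delta
\end{equation}
for every $1$-Lipschitz $\varphi:I\to\R$ that vanishes on the boundary of $I$. In polynomial time one can compute a $\gamma$-Lipschitz map $\xi:I\times I\to\R^d$, vanishing on the boundary of $I\times I$, such that the points $z'_x=z_x+\xi(y_x,z_x)$ lie in $I$ and satisfy
\begin{equation}\label{eq:exact}
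\sum_{x\in S}P(y_x,z'_x)=\sum_{x\in S}\bar P(y_x)\qquad\text{for all }P\in\Pi_K .
\end{equation}
\end{lemma}

In particular, $\|z'_x-z_x\|\le\gamma$. We check in Section~\ref{sec:analysis} that the hypotheses of both lemmas hold whenever we use them.

\paragraph{Step 4: Moving with a random sign.}
We draw one fresh uniform sign $\sigma_t\in\{-1,1\}$, common to all vertices, and set
\[
f_{t+1}(x)=f_t(x)+\sigma_tR_tz'_x .
\]

\paragraph{Step 5: The final embedding.}
For $f:V\to\R^d$, let $\mu_f$ be the periodic measure that has, for each $x\in V$, a unit mass at every point of $f(x)+N\Z^d$. Let $\eta_t$ be the uniform probability density on the cube $R_tI$. We output the bijection given by the next lemma for
\[
f=f_{t_*},\qquad \eta=\eta_{t_*}*\eta_{t_*+1}*\dots*\eta_{t_*+m-1},\qquad s=m\Lambda .
\]
Since $R_{t_*}<\Lambda$, this $\eta$ is supported in $[-s,s]^d$. It is a product of univariate piecewise polynomials, so its integrals over boxes are easy to compute.

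\begin{lemma}\label{lem:legal}
Let $\eta$ be a probability density supported in $[-s,s]^d$, where $s\ge1$, and suppose that $|\mu_f*\eta-1|\le L^{-2}$ almost everywhere. Given the integrals of $\eta$ over boxes, one can sample in polynomial time a bijection $g:V\to[N]^d$ such that, for all $u,v$,
\[
\E\|g(u)-g(v)\|\le C\big(\|f(u)-f(v)\|+s\big).
\]
\end{lemma}

The proof is in Section~\ref{sec:legal}.

\subsection{Analysis}\label{sec:analysis}

We first control the density. This part of the analysis holds for every outcome of the random choices. Write $\mu_t=\mu_{f_t}$ and $\mu_t(\varphi)=\int\varphi\,d\mu_t$. All cubes are axis-parallel. We say that $f_t$ is \emph{flat} if
\[
\Big|\mu_t(\varphi)-\int\varphi\Big|\le\delta R_t^d
\]
for every $(1/R_t)$-Lipschitz $\varphi:\R^d\to\R$ that is supported in a cube of side $3R_t$.

Suppose that $f_t$ is flat, and let $Q$ be a cell. Taking $\varphi=\max\{0,1-\dist(\cdot,Q)/R_t\}$ gives $|V_Q|\le(3^d+1)R_t^d\le(4R_t)^d$. Taking $\varphi$ supported in the closure of $Q$ gives \eqref{eq:spread}. So round $t$ is well defined. Round $0$ is also well defined, because its only group has size $n=R_0^d$.

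For a compactly supported continuous $\psi$, define
\[
\err_t(\psi)=\mu_{t+1}(\psi)-\mu_t(\psi*\eta_t).
\]
This compares round $t$ with the average effect of moving every vertex by a uniformly random vector of $R_tI$.

\begin{lemma}\label{lem:err}
Suppose that $t=0$ or that $f_t$ is flat. Let $\psi$ be supported in a cube of side $5mR_t$.
\begin{itemize}
\item[(a)] If $\psi$ is $(2/R_t)$-Lipschitz and $|\psi|\le2$, then $|\err_t(\psi)|\le K^C(D^{-1/2}+\gamma)R_t^d$.
\item[(b)] If $t\ge1$ and $\psi=\chi*\eta_{t+1}*\dots*\eta_{t+m}$ for an integrable $\chi$, then $|\err_t(\psi)|\le L^{-4}\|\chi\|_1$.
\end{itemize}
\end{lemma}

\begin{proof}
For each cell $Q$ of $\R^d$, define $F_Q(y,z)=\psi(c_Q+R_ty+\sigma_tR_tz)$ on $I\times I$. Since $I=-I$,
\[
\err_t(\psi)=\sum_Q\sum_{x\in V_Q}\big(F_Q(y_x,z'_x)-\bar F_Q(y_x)\big).
\]
At most $(5m+3)^d\le K^C$ cells have $F_Q\not\equiv0$, and each of them has $|V_Q|\le(4R_t)^d$.

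(a) Each $F_Q$ is $C$-Lipschitz. Replacing $z'_x$ by $z_x$ changes each term by at most $C\gamma$. Replacing $F_Q$ by its Bernstein polynomial changes each term by at most $C/\sqrt D$, by \eqref{eq:bern}. The remaining sum over $V_Q$ is at most $2\eps R_t^d\le2\gamma R_t^d$ in absolute value, by \eqref{eq:balanced}.

(b) Each of $\eta_{t+1},\dots,\eta_{t+m}$ is bounded by $(2/R_t)^d$, and its first partial derivatives are signed measures of total variation at most $4/R_t$. For a multi-index $\nu$ with $|\nu|\le K+1=m-1$, we put each derivative on a different factor and use the uniform bound on one of the factors that remain. This shows that $\partial^\nu\psi$ is continuous and that
\[
\|\partial^\nu\psi\|_\infty\le\|\chi\|_1(2/R_t)^d(4/R_t)^{|\nu|}.
\]
Each coordinate of $R_ty+\sigma_tR_tz$ is at most $R_t$ in absolute value. So the Taylor expansion of $\psi$ at $c_Q$ to degree $K$ gives $P_Q\in\Pi_K$ with
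\[
\|F_Q-P_Q\|_\infty\le\|\chi\|_1(2/R_t)^d\,\frac{(4d)^{K+1}}{(K+1)!}.
\]
By \eqref{eq:exact}, the polynomials $P_Q$ contribute nothing to the error. Hence
\[
|\err_t(\psi)|\le K^C\frac{(4d)^{K+1}}{(K+1)!}\|\chi\|_1\le2^{-4K}\|\chi\|_1\le L^{-4}\|\chi\|_1
\]
for large $n$.
\end{proof}

\begin{lemma}\label{lem:flat}
The maps $f_1,\dots,f_{t_*}$ are flat, and the density $\eta$ of Step 5 satisfies $|\mu_{t_*}*\eta-1|\le L^{-2}$ almost everywhere.
\end{lemma}

\begin{proof}
Since $R_0=R_1=N$ and $n=N^d$, we have
\begin{equation}\label{eq:start}
\mu_0*\eta_0=\mu_1*\eta_1=1\qquad\text{almost everywhere.}
\end{equation}
We prove by induction on $j$ that $f_j$ is flat. Let $\varphi$ be $(1/R_j)$-Lipschitz and supported in a cube of side $3R_j$. Then $|\varphi|\le2$ and $\|\varphi\|_1\le CR_j^d$.

If $j=1$, then $\mu_1(\varphi)-\int\varphi=\err_0(\varphi)$ by \eqref{eq:start}, and Lemma~\ref{lem:err}(a) applies. If $j\ge2$, put $\varphi_j=\varphi$ and $\varphi_t=\varphi_{t+1}*\eta_t$ for $t<j$. By \eqref{eq:start} we have $\mu_1(\varphi_1)=\int\varphi$, and therefore
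\begin{equation}\label{eq:tele}
\mu_j(\varphi)-\int\varphi=\sum_{t=1}^{j-1}\err_t(\varphi_{t+1}).
\end{equation}
By \eqref{eq:times}, the function $\varphi_{t+1}$ is supported in a cube of side $(3+2m)R_t\le5mR_t$. There are at most $m$ terms with $t\ge j-m$. For these $R_t\le2R_j$, so Lemma~\ref{lem:err}(a) applies. For all other terms Lemma~\ref{lem:err}(b) applies, with $\|\chi\|_1\le\|\varphi\|_1$. Thus for every $j\ge1$,
\[
\Big|\mu_j(\varphi)-\int\varphi\Big|\le\big(K^C(D^{-1/2}+\gamma)+Ct_*L^{-4}\big)R_j^d .
\]
Choose $a_2$ so that $K^CD^{-1/2}\le\delta/2$. The other terms in the bracket add up to at most $\delta/2$ for large $n$. So $f_j$ is flat.

For the second claim, let $\chi$ be integrable and supported in a cube of side $R_{t_*}$. We use the identity \eqref{eq:tele} with $j=t_*$ and $\varphi=\chi*\eta$. Now $\varphi_{t+1}=\chi*\eta_{t+1}*\dots*\eta_{t_*+m-1}$, so Lemma~\ref{lem:err}(b) applies to every term. As $\eta$ is symmetric, we get
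\[
\Big|\int\chi\cdot(\mu_{t_*}*\eta-1)\Big|\le t_*L^{-4}\|\chi\|_1\le L^{-2}\|\chi\|_1 .
\]
The claim follows because $\chi$ was arbitrary.
\end{proof}

We turn to the stretch.

\begin{lemma}\label{lem:stretch}
For all $u,v\in V$, we have $\E\|f_{t_*}(u)-f_{t_*}(v)\|\le K^C\Lambda\sqrt L\cdot\rho(u,v)$.
\end{lemma}

\begin{proof}
Condition on the soft partitions, and let $\Delta_t=f_t(u)-f_t(v)$. In a round $t\ge1$, let $\xi_Q$ be the correction used for $V_Q$, and define $\Xi(p,z)=\xi_Q((p-c_Q)/R_t,z)$ for $p\in Q$. The corrections vanish on the boundaries of the cells. Hence $\Xi$ is continuous on $\R^d\times I$, and it satisfies
\[
\|\Xi(p,z)-\Xi(\tilde p,\tilde z)\|\le\gamma\|p-\tilde p\|/R_t+\gamma\|z-\tilde z\|
\]
even when $p$ and $\tilde p$ lie in different cells. By periodicity, $z'_x=z_x+\Xi(f_t(x),z_x)$. With $i=\lfloor t/m\rfloor$, Lemma~\ref{lem:balance} now gives
\[
R_t\|z'_u-z'_v\|\le\gamma\|\Delta_t\|+C\Lambda r_i\ell_i(u,v).
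\]
This bound also holds for $t=0$. The sign $\sigma_t$ is independent of $\Delta_t$ and of $z'$, so
\[
\E\|\Delta_{t+1}\|^2=\E\|\Delta_t\|^2+R_t^2\,\E\|z'_u-z'_v\|^2
\le(1+2\gamma^2)\,\E\|\Delta_t\|^2+C\Lambda^2r_i^2\ell_i(u,v)^2 .
\]
We have $\Delta_0=0$, and $(1+2\gamma^2)^{t_*}\le e^2$ by \eqref{eq:times}. Therefore
\[
\E\|\Delta_{t_*}\|\le\big(\E\|\Delta_{t_*}\|^2\big)^{1/2}\le C\Lambda\sqrt m\,\Big(\sum_ir_i^2\ell_i(u,v)^2\Big)^{1/2}.
\]
It remains to average over the soft partitions and apply Lemma~\ref{lem:soft}.
\end{proof}

The two main theorems follow.

\begin{theorem}\label{thm:embed}
Fix $d\ge2$. Let $\rho$ be a metric of negative type on a set $V$ of $n=N^d$ points, with all nonzero distances at least $1$, that satisfies \eqref{eq:growth}. In polynomial time one can sample a bijection $g:V\to[N]^d$ such that, for all $u,v\in V$,
\[
\E\|g(u)-g(v)\|\le\alpha\cdot\rho(u,v),\qquad\text{where }\ \alpha=\tilde O\big((\log n)^{\frac12+\frac1{2d}}\big).
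\]
\end{theorem}

\begin{proof}
The rounding uses no other property of $\rho$. By Lemma~\ref{lem:flat}, all rounds are well defined and Lemma~\ref{lem:legal} applies in Step 5. Together with Lemma~\ref{lem:stretch}, it gives
\[
\E\|g(u)-g(v)\|\le K^C\Lambda\sqrt L\cdot\rho(u,v)+Cm\Lambda .
\]
Finally, $\rho(u,v)\ge1$ for $u\ne v$, and $\Lambda=K^{a_3/d}L^{1/(2d)}$.
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $d\ge2$, both bounded and unbounded \dAP have a randomized polynomial-time algorithm with approximation ratio $\tilde O\big((\log n)^{\frac12+\frac1{2d}}\big)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:embed} to an optimal solution of \eqref{sdp}. The expected cost is at most $\alpha\sqrt d$ times the unbounded optimum. By Markov's inequality, the best of $n$ independent runs is within twice this bound with probability at least $1-2^{-n}$.
\end{proof}

\subsection{Finding the soft partitions}\label{sec:soft}

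We use two known results. The first is Theorem~1 of \cite{CNR}, specialized to the counting measure and to metrics of negative type (which embed quasisymmetrically in Hilbert space with modulus $\sqrt{\cdot}$).

\begin{theorem}[Chang, Naor and Ren \cite{CNR}]\label{thm:cnr}
There are universal constants $\kappa>1$ and $\beta,p_0>0$ with the following property. For every finite metric space $(V,\rho)$ of negative type and every $r>0$, there is a random nonempty set $Z\subseteq V$ such that, whenever $\rho(u,v)\ge r$,
\[
\Pr\Big[u\in Z\ \text{ and }\ \rho(v,Z)\ge\frac{\beta r}{\sqrt{\lambda(v)}}\Big]\ge p_0,
\qquad\text{where }\ \lambda(v)=1+\log\frac{|B(v,\kappa\beta r)|}{|B(v,\beta r)|}.
\]
\end{theorem}

\begin{theorem}[Bartal \cite{Bartal}]\label{thm:bartal}
Given an $n$-point metric $\rho$ and $r>0$, one can sample in polynomial time a partition into sets of diameter at most $r$ that separates each pair $u,v$ with probability $O(\log n)\cdot\rho(u,v)/r$.
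\end{theorem}

We first turn the zero sets into vectors. The telescoping over scales is the idea behind measured descent \cite{KLMN}.

\begin{lemma}\label{lem:vectors}
In polynomial time one can compute maps $\phi_0,\dots,\phi_h:V\to\R^n$ such that $\|\phi_i(u)-\phi_i(v)\|\ge1$ whenever $\rho(u,v)\ge r_i$, and such that, for all $u,v$,
\[
\sum_ir_i^2\|\phi_i(u)-\phi_i(v)\|^2\le CL\cdot\rho(u,v)^2 .
\]
\end{lemma}

\begin{proof}
The conditions are linear in the Gram matrices of the maps $\phi_i$. By semidefinite programming, it is thus enough to show that such maps into a Hilbert space exist.

Fix $i$. Take $Z$ and $\lambda$ from Theorem~\ref{thm:cnr} with $r=r_i$, and let $r'=\beta r_i$. Define
\begin{align*}
\omega(x)&=\max_{x'\in V}\sqrt{\lambda(x')}\,\max\{0,1-2\rho(x,x')/r'\},\\
\phi(x)&=\min\big\{1,\ \omega(x)\min\{1,\rho(x,Z)/r'\}\big\}.
\end{align*}
Let $\phi_i(x)$ be the random variable $\phi(x)/\sqrt{p_0}$, viewed as a vector in $L_2$. We have $\omega\ge\sqrt\lambda\ge1$. So if $\rho(u,v)\ge r_i$, then $\phi(u)=0$ and $\phi(v)=1$ with probability at least $p_0$. This gives the first condition.

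For the second condition, let
\[
\lambda_i^*(u)=1+\log\frac{|B(u,(\kappa+1)r')|}{|B(u,r'/4)|}.
\]
We claim that $|\phi(u)-\phi(v)|\le4\sqrt{\lambda_i^*(u)}\,\rho(u,v)/r'$. This is trivial if $\rho(u,v)>r'/4$. Otherwise, only points $x'\in B(u,3r'/4)$ contribute to $\omega(u)$ or $\omega(v)$, and they satisfy $\lambda(x')\le\lambda_i^*(u)$. Hence $\omega(u)$ and $\omega(v)$ are at most $\sqrt{\lambda_i^*(u)}$, and they differ by at most $2\sqrt{\lambda_i^*(u)}\,\rho(u,v)/r'$. The claim follows.

The two radii in $\lambda_i^*(u)$ have a constant ratio, and both are halved when $i$ increases by one. So the sum telescopes, and $\sum_i\lambda_i^*(u)\le h+1+C\log n\le CL$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
Fix $i$, and let $r=r_i$. We sample three independent objects. The first is the map $\Psi_i:V\to\R^q$ obtained by applying a $q\times n$ matrix of independent standard Gaussians to $\phi_i$. The other two are a \emph{coarse} and a \emph{fine} partition from Theorem~\ref{thm:bartal}, with diameter bounds $L^2r$ and $r$.

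For $0\le c\le q$, tile $\R^q$ by cubes of side $1/2$, shifted by $c/(2q+2)$ in every coordinate. Let $W_c$ be the union of the boundaries of these cubes, and set
\[
\theta_c(x)=\min\{1,\ 4(q+1)\,\dist(\Psi_i(x),W_c)\}.
\]
Each coordinate of a point is at distance less than $1/(4q+4)$ from the walls of at most one tiling. There are $q$ coordinates and $q+1$ tilings, so $\max_c\theta_c(x)=1$.

To form $\cP_c$, first put two vertices together if their images lie in the same cube of tiling $c$ and they lie in the same coarse part. Then split each resulting set that has more than $2(7r)^d$ vertices along the fine partition. By \eqref{eq:growth}, all parts now have size at most $2(7r)^d$.

Call $u$ \emph{crowded} if more than $(7r)^d$ vertices $x$ satisfy both $r<\rho(u,x)\le L^2r$ and $\|\Psi_i(u)-\Psi_i(x)\|_\infty\le1/2$. By \eqref{eq:growth}, every vertex of a set that gets split is crowded. A Gaussian of variance at least $1$ lies in $[-\frac12,\frac12]$ with probability less than $1/2$. Hence \eqref{eq:growth} and Markov's inequality give
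\[
\Pr[u\text{ is crowded}]\le\frac{(7L^2r)^d\,2^{-q}}{(7r)^d}\le L^{-2}.
\]
Let $\mathcal B_i$ be the event that the coarse partition separates $u$ and $v$, or that $u$ is crowded and the fine partition separates them. By independence, $\Pr[\mathcal B_i]\le C\rho(u,v)/(Lr_i)$.

Suppose that $\mathcal B_i$ does not occur and that $\cP_c$ separates $u$ and $v$. Then their images lie in different cubes, so both images are within $\|\Psi_i(u)-\Psi_i(v)\|$ of $W_c$. It follows that, in all cases,
\[
\ell_i(u,v)\le4(q+1)^2\|\Psi_i(u)-\Psi_i(v)\|+(q+1)\mathbf 1_{\mathcal B_i}.
\]
Since $\E\|\Psi_i(u)-\Psi_i(v)\|^2=q\|\phi_i(u)-\phi_i(v)\|^2$, we conclude that
\[
\E\Big[\Big(\sum_ir_i^2\ell_i(u,v)^2\Big)^{1/2}\Big]
\le K^C\Big(\sum_ir_i^2\|\phi_i(u)-\phi_i(v)\|^2\Big)^{1/2}+K^C\sum_ir_i\Pr[\mathcal B_i].
\]
By Lemma~\ref{lem:vectors} and $h\le L$, this is at most $K^C\sqrt L\cdot\rho(u,v)$.
\end{proof}

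\subsection{Finding balanced displacements}\label{sec:balance}

We need a standard form of the Beck--Fiala theorem \cite{BF}; see also \cite{BG}.

\begin{lemma}\label{lem:bf}
Let $Y_1,\dots,Y_p$ be random vectors with explicitly given finite distributions. Suppose that their coordinates satisfy $|Y_{a,j}|\le M_{a,j}$, where $\sum_jM_{a,j}\le M$ for every $a$. In polynomial time one can choose a point $Y_a^*$ in the support of each $Y_a$ so that $\|\sum_a(Y_a^*-\E Y_a)\|_\infty\le2M$.
\end{lemma}

\begin{proof}
We modify the distributions, never enlarging a support. Call $a$ \emph{undecided} if its current support has at least two points. Call a coordinate $j$ \emph{heavy} if the sum of $M_{a,j}$ over the undecided $a$ exceeds $M$. As long as some index is undecided, there are fewer heavy coordinates than undecided indices.

Each undecided index lets us move probability between two points of its support. So some nonzero combination of these moves preserves the heavy coordinates of $\sum_a\E Y_a$. We follow it until a probability becomes zero, and repeat. A coordinate does not change while it is heavy, and afterwards it changes by at most $2M$ in total.
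\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Let $\Gamma:\R^d\to I$ apply the function $\zeta\mapsto2\,\dist(\zeta,\Z)-\frac12$ to each coordinate. It is $2$-Lipschitz, and it maps the uniform distribution modulo $\Z^d$ to the uniform distribution on $I$. We will choose a vector $U_{c,A}\in[0,1)^d$ for each $c$ and each part $A\in\cP_c$, and set
\[
z_x=\Gamma\Big(\sum_{c=0}^q\theta_c(x)\,U_{c,\cP_c(x)}\Big),
\]
where $\cP_c(x)$ is the part containing $x$. Every such choice satisfies $\|z_u-z_v\|\le2\sqrt d\,\ell_i(u,v)$.

If the vectors $U_{c,A}$ were independent and uniform in $[0,1)^d$, then each $z_x$ would be uniform in $I$, because some $\theta_c(x)$ equals $1$. We take them independent and uniform in $\{0,1/L,\dots,1-1/L\}^d$ instead. Rounding down to this set moves $z_x$ by at most $Cq/L$.

Let $P_1,\dots,P_J$ be an orthonormal basis of $\Pi_D$, where $J=(D+1)^{2d}$. By \eqref{eq:poly}, we have $\|P_j\|_\infty\le J$ and
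\[
|\E P_j(y_x,z_x)-\bar P_j(y_x)|\le D^C/L .
\]
Consider the vector $Y$ whose coordinates, indexed by a group $S$ and by $j\le J$, are $\sum_{x\in S}P_j(y_x,z_x)$. We fix the vectors $U_{c,A}$ for $c=0,1,\dots,q$ in turn. At stage $c$, average $Y$ over the vectors of the later stages. The result is a sum $\sum_{A\in\cP_c}Y_A$, where $Y_A$ collects the terms with $x\in A$ and depends only on $U_{c,A}$.

The $(S,j)$ coordinate of $Y_A$ is at most $|A\cap S|\,J$ in absolute value. These bounds add up to $|A|J^2\le2(7r_i)^dJ^2$. So Lemma~\ref{lem:bf} fixes the vectors of stage $c$ while changing each coordinate of the conditional expectation of $Y$ by at most $D^Cr_i^d$. All expectations can be computed directly, since each $z_x$ depends on only $q+1$ vectors, which have $L^{d(q+1)}=2^{O(K^2)}=O(n)$ joint values.

After the last stage, every $S$ and $j$ satisfy
\[
\Big|\sum_{x\in S}\big(P_j(y_x,z_x)-\bar P_j(y_x)\big)\Big|\le D^C(\Lambda^{-d}+L^{-1})R^d .
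\]
The coefficients of any $P\in\Pi_D$ in this basis have absolute sum at most $\sqrt J\,\|P\|_\infty$. So \eqref{eq:balanced} holds with $D^C(\Lambda^{-d}+L^{-1})$ in place of $\eps$. Choose $a_3$ so that $D^C\Lambda^{-d}\le\eps/2$. This is possible because $\Lambda^{-d}=K^{-a_3}L^{-1/2}$ and $\eps=K^{-a_1-1}L^{-1/2}$. For large $n$ we also have $D^C/L\le\eps/2$.
\end{proof}

\subsection{Finding the correction}\label{sec:correct}

We move the points along the gradient of a polynomial. The same device is used in the construction of spherical designs by Bondarenko, Radchenko and Viazovska \cite{BRV}.

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
Let $\cF=\{P\in\Pi_K:\bar P\equiv0\}$, with the inner product of $L_2(I\times I)$. Since $P-\bar P\in\cF$ for every $P\in\Pi_K$, it suffices to establish \eqref{eq:exact} on $\cF$. For $P\in\cF$, let
\[
\xi_P=b\,\nabla_zP,\qquad\text{where }\ b(y,z)=\prod_{j=1}^d\big(\tfrac14-y_j^2\big)\big(\tfrac14-z_j^2\big).
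\]
This map vanishes on the boundary of $I\times I$. If it is $1$-Lipschitz, then $\|\xi_P(y,z)\|$ is at most the distance from $z$ to the boundary of $I$, so $z+\xi_P(y,z)\in I$. Define $\Phi:\cF\to\cF$ by
\[
\langle\Phi(P),P_1\rangle=R^{-d}\sum_{x\in S}P_1\big(y_x,\,z_x+\xi_P(y_x,z_x)\big)\qquad\text{for all }P_1\in\cF .
\]
We need a zero of $\Phi$ close to the origin. The derivative of $\Phi$ is given by
\begin{equation}\label{eq:deriv}
\langle\Phi'(P)P_2,P_1\rangle=R^{-d}\sum_{x\in S}\xi_{P_2}(y_x,z_x)\cdot\nabla_zP_1\big(y_x,\,z_x+\xi_P(y_x,z_x)\big).
\end{equation}
In particular, $A=\Phi'(0)$ is symmetric. We claim that for some $H=K^C$, and for every large enough $a_1$, the following hold:
\begin{itemize}
\item[(i)] $\xi_P$ is $H\|P\|_2$-Lipschitz;
\item[(ii)] $\|\Phi'(P)-A\|\le H\|P\|_2$ whenever $\|P\|_2\le1/H$;
\item[(iii)] $\|\Phi(0)\|_2\le H\eps$;
\item[(iv)] $\langle AP,P\rangle\ge\|P\|_2^2/H$.
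\end{itemize}
By \eqref{eq:poly}, a polynomial $P\in\Pi_K$ and its derivatives of order at most two are bounded by $K^C\|P\|_2$ on $I\times I$. This gives (i). Together with \eqref{eq:deriv} and $|S|\le(4R)^d$ it gives (ii), and together with \eqref{eq:balanced} it gives (iii).

For (iv), let $\|P\|_2=1$ and put $F=b\,\|\nabla_zP\|^2$. Then $F\in\Pi_{2K+2}\subseteq\Pi_D$ and $\|F\|_\infty\le K^C$. The function $\bar F$ is $K^C$-Lipschitz and vanishes on the boundary of $I$. Applying \eqref{eq:balanced} and then \eqref{eq:spread}, we get
\begin{equation}\label{eq:gram}
\langle AP,P\rangle=R^{-d}\sum_{x\in S}F(y_x,z_x)\ge\int_{I\times I}F-K^C(\eps+\delta).
\end{equation}
Let $\zeta=1/(8d(K+1)^{4d})$. The points within $\zeta$ of the boundary of $I\times I$ have volume at most $4d\zeta$. By \eqref{eq:poly}, they carry at most half of the integral of $(\partial P/\partial z_j)^2$, for each $j$. At all other points, $b\ge(\zeta/2)^{2d}$. Since $\bar P\equiv0$, the Poincar\'e inequality on the unit cube, applied for each $y$, gives $\int\|\nabla_zP\|^2\ge\int P^2=1$. Hence $\int F\ge\frac12(\zeta/2)^{2d}$. As $\eps\le\delta=K^{-a_1}$, the error term in \eqref{eq:gram} is at most half of this bound when $a_1$ is large enough. This proves (iv).

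Fix such an $a_1$, large enough that also $\delta\le1/(4H^4)$. Consider the map $P\mapsto P-A^{-1}\Phi(P)$ on the ball of radius $2H^2\eps\le1/H$ around the origin of $\cF$. By (ii) and (iv), its derivative has norm at most $2H^4\eps\le1/2$ there. By (iii) and (iv), it moves the origin by at most $H^2\eps$. So it is a contraction of the ball into itself, and its iterates converge geometrically to a zero $P$ of $\Phi$. By (i), the Lipschitz constant of $\xi=\xi_P$ is at most $2H^3\delta\gamma\le\gamma$.
\end{proof}

\subsection{Legalization}\label{sec:legal}

We equalize the density by recursive halving, in the spirit of Rivi\`ere and Ye \cite{RY}. A random shift lets us use a discontinuous map.

\begin{proof}[Proof of Lemma~\ref{lem:legal}]
Translate $f$ by a uniformly random vector of $[0,N)^d$. This preserves the hypothesis and all differences $f(u)-f(v)$. The \emph{mass} of a set is the integral of $\mu_f*\eta$ over it. The cube $[0,N)^d$ has mass $n=N^d$.

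Subdivide $[0,N)^d$ dyadically, halving one coordinate at a time. The cubes of level $j$ have side $N2^{-j}$. We stop at level $j_*=\lceil\log_2N\rceil\le L$ and call its cubes \emph{leaves}. To each box $X$ of the subdivision we assign a box $X'$ whose volume is the mass of $X$. At the root, $X'=X$. When $X$ is halved, we cut $X'$ in the same coordinate, in proportion to the masses of the two halves. The boxes $X'$ of the leaves tile $[0,N)^d$.

Each proportion lies between $\frac12(1-L^{-2})$ and $\frac12(1+L^{-2})$. So every side of $X'$ is within a factor $1\pm2/L$ of the corresponding side of $X$. Let $\tau(X)$ be the lower corner of $X'$ minus the lower corner of $X$. Passing from a cube of level $j$ to one of its children changes $\tau$ by at most $C2^{-j}N/L$. Summing a geometric series, we find that two leaves in a common cube of level $j$ satisfy
\begin{equation}\label{eq:offset}
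\|\tau(X_1)-\tau(X_2)\|\le C2^{-j}N/L .
\end{equation}

Each vertex $x$ carries the unit mass $\eta(\cdot-f(x))$, taken modulo $N$. For every leaf $X$, spread the portion of this mass that lies in $X$ uniformly over $X'$. The total density is now exactly $1$. We therefore have a fractional perfect matching between $V$ and the $n$ unit cubes of $[0,N)^d$, and we compute a perfect matching in its support. This gives a bijection $\tilde g:V\to\Z_N^d$. For each $x$ there is a leaf $X_x$ that meets $f(x)+[-s,s]^d$ modulo $N$ and for which $X_x'$ meets the unit cube matched to $x$. Since leaves have side at most $1$, the point $\tilde g(x)$ is within $Cs$ of $f(x)+\tau(X_x)$ on the torus.

Fix $u,v$, and let $W=\|f(u)-f(v)\|+2s$. One cube of side $W$ contains both $f(u)+[-s,s]^d$ and $f(v)+[-s,s]^d$. Because of the random shift, this cube meets a wall of level $j$ with probability at most $dW2^j/N$. If it does not, then $X_u$ and $X_v$ lie in the same cube of level $j$. Applying \eqref{eq:offset} to the smallest cube that contains both leaves, we obtain
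\[
\E\|\tau(X_u)-\tau(X_v)\|\le\sum_{j=1}^{j_*}\frac{dW2^j}{N}\cdot\frac{C2^{-(j-1)}N}{L}\le CW .
\]
So the expected distance between $\tilde g(u)$ and $\tilde g(v)$ on the torus is at most $CW$.

Finally, listing $\Z_N$ in the order $0,-1,1,-2,2,\dots$ gives a bijection from the cycle to $[N]$ that at most doubles distances. Applying it in every coordinate turns $\tilde g$ into the required $g$.
\end{proof}

\section{An algorithm for unbounded \dAPplus}\label{sec:pins}

Here we are also given a set $T\subseteq V$ of $k\ge1$ terminals and an injection $f_T:T\to\Z^d$, which the output must extend. We follow the clustering and interleaving method of Gupta and Sidiropoulos \cite{GS}, with Theorem~\ref{thm:embed} in place of the space-filling curve.

\begin{theorem}\label{thm:pins}
For every fixed $d\ge2$, unbounded \dAPplus has a randomized polynomial-time algorithm with approximation ratio $\tilde O\big(k^{1/d}\log(2k)\cdot(\log n)^{\frac12+\frac1{2d}}\big)$.
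\end{theorem}

\begin{proof}
Add to \eqref{sdp} the constraints $\rho(t,t')=\|f_T(t)-f_T(t')\|_1$ for $t,t'\in T$. The value is still at most $\sqrt d$ times the optimum. Let $\rho$ be an optimal solution, and take $g$ and $\alpha$ from Theorem~\ref{thm:embed}.

Independently of $g$, we run the $0$-extension rounding of C\u{a}linescu, Karloff and Rabani \cite{CKR}, in the form stated in \cite[Theorem~2.1]{GS}. It samples a map $\pi:V\to T$ that fixes $T$, always satisfies $\rho(x,\pi(x))\le2\rho(x,T)$, and has
\begin{equation}\label{eq:ckr}
\Pr[\pi(u)\ne\pi(v)]\cdot\big(\rho(u,T)+\rho(v,T)\big)\le C\log(2k)\cdot\rho(u,v).
\end{equation}

Let $M=\lceil k^{1/d}\rceil$, and tile $\Z^d$ by blocks of side $M$. For each terminal $t$, choose a point $p_t$ in the block of $f_T(t)$, so that these points are distinct modulo $M$. The map
\[
x\mapsto p_{\pi(x)}+M\big(g(x)-g(\pi(x))\big)
\]
is injective and sends $t$ to $p_t$. Compose it with a permutation of $\Z^d$ that preserves every block and sends each $p_t$ to $f_T(t)$. The result $f$ is a feasible solution.

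If $\pi(u)=\pi(v)$, then $\|f(u)-f(v)\|\le CM+M\|g(u)-g(v)\|$. Otherwise,
\[
\|f(u)-f(v)\|\le CM+\rho(\pi(u),\pi(v))+M\|g(u)-g(\pi(u))\|+M\|g(v)-g(\pi(v))\| .
\]
Since $\rho(u,v)\ge1$, the expectation of the last bound over $g$ is at most $CM\alpha(\rho(u,v)+\rho(u,T)+\rho(v,T))$. By \eqref{eq:ckr}, it follows that
\[
\E\|f(u)-f(v)\|\le CM\alpha\log(2k)\cdot\rho(u,v).
\]
Summing over the edges proves the theorem.
\end{proof}

{\small
\begin{thebibliography}{KLMN05}

\bibitem[ARV09]{ARV} S.~Arora, S.~Rao and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56, 2009.

\bibitem[Bar96]{Bartal} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}, 1996.

\bibitem[BF81]{BF} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3, 1981.

\bibitem[BG81]{BG} I.~B\'ar\'any and V.~S. Grinberg. On some combinatorial questions in finite-dimensional spaces. \emph{Linear Algebra Appl.} 41, 1981.

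\bibitem[BRV13]{BRV} A.~Bondarenko, D.~Radchenko and M.~Viazovska. Optimal asymptotic bounds for spherical designs. \emph{Ann. of Math.} 178, 2013.

\bibitem[CHKR10]{CHKR} M.~Charikar, M.~Hajiaghayi, H.~Karloff and S.~Rao. $\ell_2^2$ spreading metrics for vertex ordering problems. \emph{Algorithmica} 56, 2010.

\bibitem[CKR04]{CKR} G.~C\u{a}linescu, H.~Karloff and Y.~Rabani. Approximation algorithms for the $0$-extension problem. \emph{SIAM J. Comput.} 34, 2004.

\bibitem[CMM07]{CMM} M.~Charikar, K.~Makarychev and Y.~Makarychev. A divide and conquer algorithm for $d$-dimensional arrangement. \emph{SODA}, 2007.

\bibitem[CNR25]{CNR} A.~Chang, A.~Naor and K.~Ren. Random zero sets with local growth guarantees. arXiv:2410.21931. Extended abstract: Optimal rounding for Sparsest Cut, \emph{STOC}, 2025.

\bibitem[ENRS00]{ENRS} G.~Even, J.~Naor, S.~Rao and B.~Schieber. Divide-and-conquer approximation algorithms via spreading metrics. \emph{J. ACM} 47, 2000.

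\bibitem[FL07]{FL} U.~Feige and J.~R. Lee. An improved approximation ratio for the minimum linear arrangement problem. \emph{Inform. Process. Lett.} 101, 2007.

\bibitem[FRT04]{FRT} J.~Fakcharoenphol, S.~Rao and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. System Sci.} 69, 2004.

\bibitem[GS13]{GS} A.~Gupta and A.~Sidiropoulos. Minimum $d$-dimensional arrangement with fixed points. arXiv:1307.6627, 2013.

\bibitem[Han89]{Hansen} M.~D. Hansen. Approximation algorithms for geometric embeddings in the plane with applications to parallel processing problems. \emph{FOCS}, 1989.

\bibitem[KLMN05]{KLMN} R.~Krauthgamer, J.~R. Lee, M.~Mendel and A.~Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.} 15, 2005.

\bibitem[Rao99]{Rao} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. \emph{SoCG}, 1999.

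\bibitem[RV13]{RV} D.~Rotter and J.~Vygen. $d$-dimensional arrangement revisited. \emph{Inform. Process. Lett.} 113, 2013.

\bibitem[RY96]{RY} T.~Rivi\`ere and D.~Ye. Resolutions of the prescribed volume form equation. \emph{NoDEA} 3, 1996.

\end{thebibliography}
}

\end{document}
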